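\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\title[Spectral gap for the Toda chain]{A polynomial spectral gap for the Toda chain with heat baths at its ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

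\begin{document}

\begin{abstract}
We study the Toda chain of $N$ particles under positive pressure. The two end particles are coupled to Langevin heat baths of equal temperature, and there is no noise in the bulk. We prove that, at every temperature, pressure and friction, the spectral gap of the generator is at least $N^{-A}$ for large $N$, where $A$ is an absolute constant. To our knowledge, polynomial bounds were previously available only for harmonic chains and for perturbations of them that vanish as $N\to\infty$. The proof sends solitons through the chain and combines the resulting Darboux transformations into the lattice shift, which moves every observable out of the system.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We ask how long it takes two heat baths, acting only on the end particles of a nonlinear chain, to bring the whole chain to equilibrium. For the Toda chain we show that this time is at most a fixed power of the length. The nonlinearity does not depend on the length, and no parameter is assumed to be small.

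\subsection{Description of the model}
Take $N$ particles of unit mass, with positions $q_x$ and momenta $p_x$. For $1\le x<N$ put $r_x=q_{x+1}-q_x$ and $a_x=e^{-r_x/2}$. Neighbours interact through the Toda potential $e^{-r}$, and a constant force $P>0$, the pressure, pushes both ends inwards. The energy is
\[
H_N=\sum_{x=1}^N\frac{p_x^2}{2}+\sum_{x=1}^{N-1}\big(e^{-r_x}+Pr_x\big).
\]
The baths have inverse temperature $\beta>0$ and friction constants $\gamma_1,\gamma_N>0$, all independent of $N$. With $\gamma_x=0$ for $1<x<N$ and $a_0=a_N=0$, the dynamics is
\begin{equation}\label{eq:SDE}
\begin{split}
dr_x&=(p_{x+1}-p_x)\,dt,\\
dp_x&=\big(a_{x-1}^2-a_x^2+P\delta_{x,1}-P\delta_{x,N}-\gamma_xp_x\big)\,dt+\sqrt{2\gamma_x/\beta}\,dW_x,
\end{split}
\end{equation}
where $W_1,W_N$ are independent Wiener processes. The generator is
\[
\cL=\cA_N+\cD,\qquad \cD=\sum_{x\in\{1,N\}}\gamma_x\big(\beta^{-1}\partial_{p_x}^2-p_x\partial_{p_x}\big),
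\]
where $\cA_N$ is the Hamiltonian vector field of $H_N$.

The Gibbs measure $\mu_N\propto e^{-\beta H_N}\,dr\,dp$ is invariant. Under it the variables are independent, the $p_x$ are Gaussian, and the $a_x^2$ are Gamma distributed. In $L^2(\mu_N)$ the operator $\cA_N$ is antisymmetric and $\cD$ is symmetric, with
\[
\cE(f):=-\langle f,\cD f\rangle=\beta^{-1}\sum_{x\in\{1,N\}}\gamma_x\|\partial_{p_x}f\|^2 .
\]
Let $\cP_t$ be the Markov semigroup, and let $\|\cP_t-\mu_N\|$ be its norm on the functions of mean zero in $L^2(\mu_N)$. The \emph{spectral gap} and the \emph{relaxation time} are
\[
\lambda_S=-\lim_{t\to\infty}t^{-1}\log\|\cP_t-\mu_N\|,\qquad
t_{\rm rel}=\inf\{t:\|\cP_t-\mu_N\|\le e^{-1}\}.
\]

\subsection{State of the art and motivation}
Hamiltonian chains with reservoirs at their ends are the basic microscopic models of heat conduction \cite{BLR00}. At fixed $N$, exponential convergence to the steady state is known for large classes of potentials of polynomial growth \cite{RBT02,Car07,CEHRB18}. These proofs give no useful dependence on $N$. For other potentials the gap vanishes already at finite $N$ \cite{HM09}.

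The search for quantitative rates goes back to Villani \cite[Section 9.2]{Vil09}. For harmonic chains the answer is due to Becker and Menegaki \cite{BM20}. The gap has order $N^{-3}$ when all oscillators are identical, and it is exponentially small in the presence of disorder or of a strong impurity. Harmonic interactions of longer range are treated in \cite{BMY23}. The dependence on $N$ for nonlinear chains is listed in \cite{BM20} as an open question.

The closest results on that question are perturbative. Menegaki \cite{Men20} obtained polynomial rates when the Hessian of the anharmonic part is bounded by a negative power of $N$. Lu \cite{Lu26} proved decay of entropy in time $\cO(N^3)$ when that Hessian is at most a small multiple of $N^{-3}$ and the third derivatives are of the same order. Both works allow unequal temperatures, but in both the chain becomes harmonic as $N\to\infty$. We know of no earlier polynomial bound for a fixed nonlinear interaction without noise in the bulk.

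\smallsection{Integrability and relaxation}
The Toda lattice is integrable, and much is known about its large-scale dynamics without baths \cite{Spo20,AN26a,AN26b}. For boundary-driven integrable quantum chains, polynomial gaps have been observed numerically \cite{Zni15}. Integrability does not, however, solve \eqref{eq:SDE}, because the boundary terms break it.

Integrability also supplies candidates for slow observables. In a thermal state the Lax matrix is a random Jacobi matrix with localized eigenvectors. Most of its eigenvalues are therefore conserved quantities of the bulk dynamics that, at a given instant, are coupled exponentially weakly to the baths. Localization of this kind causes the exponentially small gaps in \cite{BM20}. Moreover, the gap concerns all of $L^2(\mu_N)$, including functions that oscillate arbitrarily fast or are supported on very atypical states.

\subsection{Main results}

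\begin{theo}\label{theo:main}
There is an absolute constant $A$ with the following property. For all $\beta,P,\gamma_1,\gamma_N>0$ there is $N_0$ such that, for $N\ge N_0$ and $t\ge0$,
\[
1-\frac{2(\gamma_1+\gamma_N)t}{N}\ \le\ \|\cP_t-\mu_N\|\ \le\ e^{\pi/2}\,e^{-t/N^{A}} .
\]
In particular, $\lambda_S\ge N^{-A}$ and $N\lesssim t_{\rm rel}\le 3N^A$.
\end{theo}

The prefactor does not depend on $N$, so the theorem also controls initial laws far from equilibrium.

\begin{theo}\label{theo:TV}
Let $N\ge N_0$, and let $\nu$ be a probability measure with relative entropy $\mathsf H$ with respect to $\mu_N$. Then, for $t>0$,
\[
\|\nu\cP_t-\mu_N\|_{\rm TV}\le(\mathsf H+3)N^A/t .
\]
\end{theo}

A Gibbs state of any other temperature and pressure has $\mathsf H\lesssim N$. A chain prepared in such a state thus thermalizes in total variation in a time $\lesssim N^{A+1}$.

\smallsection{Idea of the proof}
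Slow relaxation would give an approximate eigenfunction $f$ of $\cL$ that hardly depends on $p_1$ and $p_N$. We place the chain inside a long periodic Toda lattice. Up to a phase, $f$ is then almost conserved by the periodic dynamics with a very weak noise. It is also unaffected by anything done outside the chain.

We insert a soliton to the left of the chain, let it pass through, remove it on the right, and run time backwards. The net effect is a Darboux transformation $Q_\lambda$, where $\lambda$ is the speed of the soliton. An a priori bound on the states that carry $f$ shows that $\lambda$ of order $\sqrt{\log N}$ suffices. The Boltzmann factor $e^{-\beta\lambda^2/2}$ of such a soliton is only polynomially small.

Each $Q_\lambda$ is the lattice shift composed with a flow of the Toda hierarchy. In a suitable product of polynomially many $Q_\lambda^{\pm1}$ these flows cancel. Hence $f$ is close to a translate of itself that depends on disjoint variables, which is impossible. The weak noise perturbs all these maps, and $f$ has no useful modulus of continuity, so we control the perturbations through their Jacobians.

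The algebra that we use is classical. The factorization solution of the Toda flows is due to Kostant and Symes \cite{Kos79,Sym82}. Solitons on an arbitrary background are constructed in \cite{GHSZ93,Tes00}, and Darboux transformations are related to Toda flows in \cite{Kni93}. We also use Wei's resolvent criterion \cite{Wei21} and the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ88}. The soliton plays a role like that of the mobile clusters in gap estimates for constrained lattice gases \cite{BT04}.

\smallsection{Open questions}
\begin{itemize}
\item Our exponent $A$ is effective but very large. We do not determine the true order of $\lambda_S$ or of $t_{\rm rel}$.
\item The proof uses the explicit invariant measure and both baths. Unequal temperatures, and a single bath, are not covered.
\item The proof needs solitons that cross the chain without losing energy. The problem remains open for non-integrable potentials.
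\end{itemize}

\smallsection{Notation}
Constants implied by $\lesssim$ may depend on $\beta,P,\gamma_1,\gamma_N$. Constants implied by $\cO$ are absolute, and so is the exponent in $N^{\cO(1)}$. We always assume that $N$ is sufficiently large, depending on the parameters and on the exponents under discussion, and $o(1)$ refers to $N\to\infty$.

On phase space, $|\cdot|$ is the maximum norm. A map is \emph{tame} on a set if it is smooth near that set and its first and second derivatives are $N^{\cO(1)}$ on it, uniformly in any auxiliary parameters. We fix
\[
V=6\sqrt{\beta^{-1}\log N},\quad R=9V,\quad v=10^4R,\quad T=N^5,\quad M=2N^6 .
\]

\section{Mathematical preliminaries}

\begin{prop}[{\cite[Theorem 1.3]{Wei21}}]\label{prop:Wei}
Let $\mathcal G$ generate a strongly continuous contraction semigroup on a complex Hilbert space. Let $\sigma$ be the infimum of $\|(\mathcal G-i\omega)f\|$ over all $\omega\in\RR$ and all unit vectors $f$ in the domain. Then $\|e^{t\mathcal G}\|\le e^{\pi/2-\sigma t}$ for $t\ge0$.
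\end{prop}

\begin{lemm}\label{lemm:core}
The space $C_c^\infty$ is a core for the generator of $\cP_t$ in $L^2(\mu_N)$.
\end{lemm}

\begin{proof}
It suffices to show that $(1-\cL)C_c^\infty$ is dense. Let a real function $g$ be orthogonal to it, so that $g=(-\cA_N+\cD)g$ as distributions. Successive brackets of $\partial_{p_1}$ with the drift produce $\partial_{r_1},\partial_{p_2},\partial_{r_2},\dots$, so $g$ is smooth by H\"ormander's theorem \cite{Hor67}.

Let $\chi_k=\chi(H_N/k)$, where $\chi\in C_c^\infty(\RR)$ equals $1$ near $0$. Then $\chi_k$ has compact support, $\cA_N\chi_k=0$ and $|\partial_{p_x}\chi_k|^2\lesssim1/k$. Testing the equation against $\chi_k^2g$ gives $\|\chi_kg\|^2+\cE(\chi_kg)\lesssim\|g\|^2/k$. Hence $g=0$.
\end{proof}

\smallsection{The ring}
Let $\cX\simeq\RR^{2M}$ be the space of $M$-periodic sequences $z=(r_x,p_x)_{x\in\ZZ}$. Let $\mu\propto e^{-\beta H}\,dz$, where $H$ is the sum of $p_x^2/2+e^{-r_x}+Pr_x$ over one period. We split $z=(z_\inn,z_\out)$ with
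\[
z_\inn=(r_1,\dots,r_{N-1},p_1,\dots,p_N).
\]
The law of $z_\inn$ under $\mu$ is $\mu_N$, and we regard functions of the chain as functions on $\cX$. The shift is $(Sz)_x=z_{x+1}$. The Toda equations
\begin{equation}\label{eq:Toda}
\dot r_x=p_{x+1}-p_x,\qquad \dot p_x=a_{x-1}^2-a_x^2
\end{equation}
define a vector field $\cA$ and a flow $\Phi_t$ on $\cX$. They are equivalent to $\dot L=[B,L]$ for the following operators on $\ell^2(\ZZ)$:
\begin{align*}
(L\psi)_x&=a_{x-1}\psi_{x-1}+p_x\psi_x+a_x\psi_{x+1},\\
(B\psi)_x&=\tfrac12(a_{x-1}\psi_{x-1}-a_x\psi_{x+1}).
\end{align*}
The same holds with finite matrices for an \emph{open chain}, by which we mean finitely many particles with the two outermost $a$'s set to zero. In both cases $|p_x|,a_x\le\|L\|$.

For $0<\kappa\le1$ we shall use the processes with generators $\cA+\kappa\cD$ on the ring and $\cA_N+\kappa\cD$ on the chain. As usual for Langevin dynamics at a single temperature, they do not explode and they preserve the Gibbs measure. Reversing time in the stationary process changes the sign of the Hamiltonian part of the generator. The next lemma shows that an approximate eigenfunction for $\kappa=1$ is almost conserved for much smaller $\kappa$ too.

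\begin{lemm}[Change of friction]\label{lemm:LZ}
Let $Z$ be the stationary process with generator $\cA+\kappa\cD$. Let $f$ be a constant plus a $C_c^\infty$ function of $z_\inn$, and let $\omega\in\RR$. Then
\[
\big(\EE|f(Z_t)-e^{i\omega t}f(Z_0)|^2\big)^{1/2}\le t\|(\cA+\cD-i\omega)f\|+\big(2t\cE(f)/\kappa\big)^{1/2}.
\]
The same holds on the chain, with $\cA_N$ in place of $\cA$.
\end{lemm}

\begin{proof}
Put $h=(\cA+\cD-i\omega)f$ and $F_s=e^{-i\omega s}f(Z_s)$. It\^o's formula for the process and for its time reversal gives
\begin{align*}
F_t-F_0&=\int_0^te^{-i\omega s}\big(h-(1-\kappa)\cD f\big)(Z_s)\,ds+\mathcal M,\\
F_0-F_t&=\int_0^te^{-i\omega s}\big(-h+(1+\kappa)\cD f\big)(Z_s)\,ds+\mathcal M',
\end{align*}
with $\EE|\mathcal M|^2=\EE|\mathcal M'|^2=2\kappa t\cE(f)$. Multiply the first line by $1+\kappa$ and the second by $1-\kappa$, and add. The terms with $\cD f$ cancel, and division by $2\kappa$ gives the claim.
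\end{proof}

\smallsection{The Toda hierarchy}
Let $\varphi$ be a power series with real coefficients that is bounded on the disc $|s|<100R$. Write $|\varphi|$ for its supremum there. Let $\Phi^\varphi$ be the time-one map of
\begin{equation}\label{eq:hier}
\begin{split}
\dot r_x&=\varphi(L)_{x+1,x+1}-\varphi(L)_{xx},\\
\dot p_x&=a_{x-1}\varphi(L)_{x-1,x}-a_x\varphi(L)_{x,x+1}.
\end{split}
\end{equation}
The choice $\varphi(s)=ts$ gives $\Phi_t$. Parts (1)--(3) below are classical, and we include the short proof.

\begin{lemm}\label{lemm:hier}
The following hold on $\{z\in\cX:\|L(z)\|\le10R\}$.
\begin{enumerate}
\item $\Phi^\varphi$ preserves $\|L\|$ and $\mu$, commutes with $S$, and changes each $r_x$ by at most $2|\varphi|$.
\item $L(\Phi^\varphi z)=C^{-1}L(z)C$ and $CC^T=e^{-\varphi(L(z))}$, where $C$ and $C^{-1}$ are bounded, periodic and lower triangular. Moreover
\[
\log C_{xx}=-\frac12\int_0^1\varphi\big(L(\Phi^{t\varphi}z)\big)_{xx}\,dt .
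\]
\item $\Phi^{\varphi_1}\Phi^{\varphi_2}=\Phi^{\varphi_1+\varphi_2}$.
\item The first two derivatives of $\Phi^\varphi$ are at most $Re^{\cO(1+|\varphi|)}$. If $|\varphi|\le1$, then $\Phi^\varphi-\id$ and its derivative are $\cO(R|\varphi|)$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\Lambda$ be the lower triangular operator with $\Lambda+\Lambda^T=\varphi(L)$. It is bounded, since $L^k$ has at most $2k+1$ nonzero diagonals. The commutator $[\Lambda,L]=-[\Lambda^T,L]$ is symmetric and has only one superdiagonal, so it is tridiagonal. Comparing entries shows that \eqref{eq:hier} reads $\dot L=[\Lambda,L]$.

Solve $\dot C=-C\Lambda$ with $C(0)=1$. Then $L(t)=C^{-1}L(0)C$, so the spectrum is preserved and the flow is global. Also
\[
\tfrac{d}{dt}(CC^T)=-C\varphi(L(t))C^T=-\varphi(L(0))CC^T .
\]
This proves (2).

The factor $C$ is the only one with a positive diagonal and the stated triangularity. Indeed, the quotient of two such factors is orthogonal, and both it and its inverse are lower triangular, so it is the identity. Now let $C_2$ be the factor for $(z,\varphi_2)$ and $C_1$ the factor for $(\Phi^{\varphi_2}z,\varphi_1)$. Then $C_2C_1(C_2C_1)^T=e^{-(\varphi_1+\varphi_2)(L(z))}$, and (3) follows.

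The sums of $r_x$ and of $(L^2)_{xx}$ over a period are conserved, hence so is $H$. Let $F$ be the trace per period of a primitive of $\varphi$ evaluated at $L$. Then \eqref{eq:hier} reads $\dot r_x=\partial_{p_{x+1}}F-\partial_{p_x}F$ and $\dot p_x=\partial_{r_x}F-\partial_{r_{x-1}}F$, which is divergence free. So $\mu$ is preserved, and the rest of (1) is read off from \eqref{eq:hier}.

For (4), use the variables $(r,p/R)$. On the complex unit polydisc about a point with $\|L\|\le10R$ we have $\|L\|\le25R$, so the vector field is $\cO(|\varphi|)$ there. By Cauchy's estimate its first two derivatives at the centre are $\cO(|\varphi|)$. Gronwall's lemma gives the claim.
\end{proof}

We also need a crude bound on the speed of propagation. Sharper bounds are given in \cite{IST12}.

\begin{lemm}\label{lemm:LR}
Consider two solutions of \eqref{eq:Toda} for $|x-x_0|\le N^6/2$ and $0\le t\le T$, with $|p_x|,a_x\le4\log N$. If they agree at $t=0$, then their values at $x_0$ differ by at most $e^{-N^6}$.
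\end{lemm}

\begin{proof}
Let $D_k(t)$ be the largest difference of coordinates at the sites $|x-x_0|\le k$, and let $d=\lfloor N^6/2\rfloor-1$. Then $D_d\le16T\log N$, and $D_k(t)\le32\log^2N\int_0^tD_{k+1}$ for $k<d$. Hence
\[
D_0\le16T\log N\cdot(32T\log^2N)^d/d!\le e^{-N^6}.\qedhere
\]
\end{proof}

\smallsection{Good sets and small maps}
For $1\le j\le9$ let
\[
\cK_j=\{z\in\cX:\ \|L(z)\|\le jR,\ \max_xr_x\le2jN^3\}.
\]
The set $\cK_{j+1}$ contains the $\frac1{10}$-neighbourhood of $\cK_j$. We call a map $E:\cX\to\cX$ \emph{$\delta$-small} if $E-\id$ is bounded by $\delta$, is $\delta$-Lipschitz, and vanishes outside $\cK_9$. For $\delta\le N^{-7}$ such a map is invertible and preserves $\mu$ up to a factor $1+o(1)$. This and three other elementary facts are proved in Lemma \ref{lemm:small}.

\section{Proofs of the main results}

\subsection{Reduction to quasimodes}
Let $0<\varepsilon\le1$. An \emph{$\varepsilon$-quasimode} is a function $f$ of the chain, equal to a constant plus a function in $C_c^\infty$, such that
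\[
\mu_N(f)=0,\qquad\|f\|=1,\qquad\|(\cL-i\omega)f\|\le\varepsilon^2\quad\text{for some }\omega\in\RR .
\]

\begin{prop}\label{prop:none}
There is an absolute constant $K_*$ such that, for large $N$, there is no $N^{-K_*}$-quasimode.
\end{prop}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Apply Proposition \ref{prop:Wei} to the functions of mean zero. By Lemma \ref{lemm:core} and Proposition \ref{prop:none}, $\sigma\ge N^{-2K_*}$. This is the upper bound, with $A=2K_*$.

For the lower bound, apply It\^o's formula to $H_N$ along the stationary process and along its time reversal. Since $\cA_NH_N=0$, the two drifts are equal. Subtracting gives $2(H_N(Z_t)-H_N(Z_0))=\mathcal M-\mathcal M'$, so
\[
\EE\big(H_N(Z_t)-H_N(Z_0)\big)^2\le2t\cE(H_N)=2t(\gamma_1+\gamma_N)\beta^{-2}.
\]
The function $g=H_N-\mu_N(H_N)$ has $\|g\|^2\ge N/(2\beta^2)$. Therefore $\langle g,\cP_tg\rangle\ge(1-2(\gamma_1+\gamma_N)t/N)\|g\|^2$.
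\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:TV}]
Let $g=d\nu/d\mu_N$ and $b=t/N^A$. The part of $g$ on $\{g>e^b\}$ has mass at most $(\mathsf H+1)/b$. The remaining part has $L^2$ norm at most $e^{b/2}$, and we apply Theorem \ref{theo:main} to it, using the adjoint semigroup. The distance is then at most
\[
(\mathsf H+1)/b+\tfrac12e^{\pi/2-b/2}\le(\mathsf H+3)/b.\qedhere
\]
\end{proof}

The rest of the paper proves Proposition \ref{prop:none}. From now on $f$ is an $\varepsilon$-quasimode. Taking the real part of $\langle f,(\cL-i\omega)f\rangle$ gives $\cE(f)\le\varepsilon^2$. On the ring,
\[
\cA f=\cA_Nf+(a_0^2-P)\partial_{p_1}f-(a_N^2-P)\partial_{p_N}f .
\]
Here $a_0$ and $a_N$ are independent of $z_\inn$, so $\|(\cA+\cD-i\omega)f\|\lesssim\varepsilon$. By Lemma \ref{lemm:LZ}, the stationary processes with parameter $\kappa$, both on the chain and on the ring, satisfy
\begin{equation}\label{eq:inv}
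\EE|f(Z_t)-e^{i\omega t}f(Z_0)|^2\lesssim\varepsilon^2(t^2+t/\kappa).
\end{equation}

\subsection{A priori bounds on quasimodes}
We first show that $f$ cannot be concentrated on states with fast particles or very long bonds. The main step is deterministic.

\begin{lemm}[The end velocities control the interior]\label{lemm:ends}
Let $\tau=2N^3$. Let an open Toda chain of $N$ particles evolve on $[0,\tau]$ under continuous external forces $F_x=P\delta_{x,1}-P\delta_{x,N}+\zeta_x(t)$. Assume that
\[
|p_1|,|p_N|\le V\ \text{ on }[0,\tau],\qquad \tau\int_0^\tau\sum_x|\zeta_x|\,dt\le\tfrac12 .
\]
Then $\|L(0)\|\le3V$ and $\max_xr_x(0)\le2N^3$.
\end{lemm}

\begin{proof}
\emph{Step 1: a bound on $h(t,s)=(e^{sL(t)})_{NN}$.}
The entries of $e^{sL}$ are nonnegative for $s\ge0$. By Duhamel's formula, the derivatives
\[
\partial_{p_x}h=\int_0^s(e^{uL})_{Nx}(e^{(s-u)L})_{xN}\,du
\]
are nonnegative and add up to $sh$. Also $\partial_{p_N}h=h*h$, where the convolution is in $s$. The Lax equation gives
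\[
\partial_th=a_{N-1}(e^{sL})_{N-1,N}+\sum_xF_x\partial_{p_x}h ,
\]
while $\partial_sh=p_Nh+a_{N-1}(e^{sL})_{N-1,N}$. Hence
\[
(\partial_s-\partial_t)h\le Vh+P\,h*h+\tau\sum_x|\zeta_x|\,h .
\]
Let $\bar h(s)=\sup_{0\le t\le\tau-s}e^{-Vs}h(t,s)$. We integrate along the lines $t+s=\mathrm{const}$, starting from $h(\cdot,0)=1$. Gronwall's lemma yields
\[
\bar h(s)\le2+2P\int_0^s\bar h*\bar h .
\]
Put $\alpha=5\sqrt P$ and $m(s)=\int_0^se^{-\alpha u}\bar h(u)\,du$. Then $\alpha m\le2+2Pm^2$. This inequality fails at $m=4/\alpha$, and $m(0)=0$, so $m<4/\alpha$ by continuity. Consequently $e^{-\alpha s}\bar h(s)\le2+2Pm^2\le4$, that is,
\begin{equation}\label{eq:heat}
h(t,s)\le4e^{(V+\alpha)s}\qquad\text{for }t+s\le\tau .
\end{equation}

\emph{Step 2: a bound on $\|L\|$ in terms of the length $\ell=\sum_xr_x$.}
Let $\psi>0$ be the unit eigenvector of $L(t)$ for its largest eigenvalue $\lambda_+$. The eigenvalue equation gives $a_x\psi_x\le2\|L\|\psi_{x+1}$. Some entry of $\psi$ is at least $N^{-1/2}$, and $a_x\le\|L\|$ for all $x$. Hence
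\[
\psi_N^2\ge N^{-1}e^{-\ell}(2\|L\|)^{-2(N-1)} .
\]
We insert $h\ge e^{s\lambda_+}\psi_N^2$ into \eqref{eq:heat} with $s=N^3$, and obtain
\[
\lambda_+\le V+\alpha+1+\ell/N^3+4\|L\|/N^2 .
\]
The reflection $(q_x,p_x)\mapsto(-q_{N+1-x},-p_{N+1-x})$ preserves the hypotheses and changes the sign of the spectrum. Therefore
\begin{equation}\label{eq:Lell}
\|L(t)\|\le2V+2\max(\ell(t),0)/N^3\qquad\text{for }t\le N^3 .
\end{equation}

\emph{Step 3: a bound on the length.}
Suppose that $\ell_0:=\ell(0)>N^3$, and let $t_1=N^{3/2}$. On $[0,t_1]$ we have $\ell\le2\ell_0$, and so $\|L\|\le3V\ell_0/N^3$. Choose $k$ with $r_k(0)\ge\ell_0/N$. Since $|\dot r_k|\le2\|L\|$, we have $r_k\ge N^2/2$ on $[0,t_1]$.

The particles $1,\dots,k$ thus form an open chain, with Lax matrix $L'$ say. It is driven by the force $P$ on its first particle and by further forces of total absolute impulse at most $1$. Now
\[
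\partial_{p_x}\tr\arctan L'=\big((1+L'^2)^{-1}\big)_{xx}\in[0,1].
\]
For $x=1$ this is at least $(1+p_1^2+a_1^2)^{-1}$, by Jensen's inequality. The equation for $p_1$ gives $\int_0^{t_1}a_1^2\le Pt_1+2V+1$. The quantity $\tr\arctan L'$ is conserved in the absence of external forces, and it can change by at most $\pi N$. By Cauchy--Schwarz,
\[
\pi N+1\ge P\int_0^{t_1}\frac{dt}{1+p_1^2+a_1^2}\gtrsim\frac{N^{3/2}}{V^2},
\]
which is false for large $N$.

So $\ell_0\le N^3$, and \eqref{eq:Lell} gives $\|L(0)\|\le3V$. Every $r_x(0)$ is then at least $-2\log(3V)$. Since their sum is at most $N^3$, each is at most $2N^3$.
\end{proof}

\begin{prop}\label{prop:tight}
We have $\mu(\cK_1)=1-o(1)$. If $\varepsilon\le N^{-20}$, then also $\int_{\cK_1}|f|^2\,d\mu=1-o(1)$.
\end{prop}

\begin{proof}
A state lies in $\cK_1$ if $|p_x|,a_x\le3V$ and $r_x\le2N^3$ for all $x$. Under $\mu$, each of these conditions fails with probability $\lesssim N^{-100}$. This proves the first claim. It also disposes of $z_\out$ in the second, because $z_\out$ has the same law under $|f|^2\mu$ as under $\mu$.

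To treat $z_\inn$, run the chain with $\kappa=N^{-24}$ and initial law $|f|^2\mu_N$. Let $x\in\{1,N\}$ and $\mathcal B=\{|p_x|>V/2\}$. By the Gaussian Poincar\'e inequality, $f$ differs from its average over $p_x$ by $\lesssim\varepsilon$ in $L^2$. Hence
\[
\int_{\mathcal B}|f|^2\,d\mu_N\lesssim\mu_N(\mathcal B)+\varepsilon^2\lesssim N^{-4}.
\]
Our process has density $|f(Z_0)|^2$ with respect to the stationary one. So \eqref{eq:inv} gives, for $t\le\tau$,
\[
\mathbb P(Z_t\in\mathcal B)\lesssim\int_{\mathcal B}|f|^2\,d\mu_N+\varepsilon^2N^{27}\lesssim N^{-4}.
\]
With probability $1-o(1)$ we therefore have $|p_1|,|p_N|\le V/2$ at all integer times in $[0,\tau]$, and $|W_1|,|W_N|\le N^2$ on $[0,\tau]$. We work on this event.

The function $y=p_N-\sqrt{2\kappa\gamma_N/\beta}\,W_N$ satisfies $\dot y\ge-P-1-\kappa\gamma_Ny$, because $a_{N-1}^2\ge0$. Thus $e^{\kappa\gamma_N(t-j)}y(t)+2(P+1)(t-j)$ is nondecreasing on each interval $[j,j+1]$, and it lies between its values at the endpoints. It follows that $|p_N|\le V-1$ on all of $[0,\tau]$. The same argument applies to $-p_1$.

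The impulses of the baths,
\[
\eta_x(t)=-\kappa\gamma_x\int_0^tp_x+\sqrt{2\kappa\gamma_x/\beta}\,W_x(t),
\]
therefore satisfy $|\eta_x|\lesssim N^{-10}$. The equations for $p_1$ and $p_N$ give $\int_0^\tau(a_1^2+a_{N-1}^2)\lesssim N^3$.

Put $\hat p_x=p_x-\eta_x$ and $\hat r_x=r_x-\int_0^t(\eta_{x+1}-\eta_x)$. Among the bonds, only $r_1$ and $r_{N-1}$ are changed, and by $\lesssim N^{-7}$. The new variables describe an open chain as in Lemma \ref{lemm:ends}, with
\[
\sum_x|\zeta_x|\lesssim N^{-7}(a_1^2+a_{N-1}^2).
\]
So $\tau\int_0^\tau\sum_x|\zeta_x|\lesssim N^{-1}$, and the lemma applies. At time $0$ the new and the old variables coincide, which gives the required bounds on $z_\inn$.
\end{proof}

\subsection{Polynomial stability of the Toda flow}
For a continuous path $b:[0,T]\to\RR^2$ with $b(0)=0$, let $\Psi^b_{\pm T}:\cX\to\cX$ be the time-$T$ solution map of the equation with generator $\pm\cA+\kappa\cD$, with $(W_1,W_N)$ replaced by $b$. It is defined path by path, because the noise is additive.

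\begin{prop}\label{prop:stable}
The maps $\Phi_t$, $|t|\le T$, are tame on $\{\|L\|\le\log N\}$. Moreover, there is an absolute constant $K_0$ such that, for $\kappa\le N^{-K_0}$ and $|b|\le N^3$, the maps $\Psi^b_{\pm T}$ are tame on this set and satisfy there
\[
|\Psi^b_{\pm T}-\Phi_{\pm T}|\le N^{\cO(1)}\sqrt\kappa .
\]
\end{prop}

\begin{proof}
\emph{Step 1: open chains.}
For an open chain of $M$ particles without external forces, we have the classical formula
\begin{equation}\label{eq:minor}
\sum_{x>k}\int_0^tp_x=\log\det\big[(e^{tL(0)})_{xy}\big]_{x,y>k}.
\end{equation}
To check it, let $\mathbf L$ and $\mathbf B$ be the derivations that $L$ and $B$ induce on $\bigwedge^{M-k}\RR^M$. Let $\mathbf e=e_{k+1}\wedge\dots\wedge e_M$, and let $\mathbf e'$ be obtained from $\mathbf e$ by replacing $e_{k+1}$ with $e_k$. Then
\[
\mathbf L\mathbf e=\Big(\sum_{x>k}p_x\Big)\mathbf e+a_k\mathbf e',\qquad\mathbf B\mathbf e=-\tfrac12a_k\mathbf e' .
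\]
So the minor $h(t,s)=\langle\mathbf e,e^{s\mathbf L(t)}\mathbf e\rangle$ satisfies $(\partial_s-\partial_t)\log h=\sum_{x>k}p_x$. Integrating along $t+s=\mathrm{const}$ gives \eqref{eq:minor}.

In the standard basis, the diagonal entries of $\mathbf L$ are sums of momenta, and every nonzero off-diagonal entry is some $e^{-r_x/2}$. Let $t\ge0$. By the Lie product formula, the minor is a limit of positive combinations of exponentials of linear forms in $(r,p)$. The right side of \eqref{eq:minor} is therefore a \emph{convex} function of the initial state.

This function is bounded in absolute value by $Mt\|L\|$. On the unit ball about a state with $\|L\|\le\log N$ we have $\|L\|\le4\log N$. By convexity, its derivative at such a state is at most $8MT\log N$. Now $r_x(t)-r_x(0)$ is a second difference in $k$ of the quantities \eqref{eq:minor}, and $p_x(t)-p_x(0)=\int_0^t(a_{x-1}^2-a_x^2)$. So the flow of the open chain has derivative $N^{\cO(1)}$.

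\emph{Step 2: the ring.}
Fix a site $x_0$ and remove the bond opposite to it. This gives an open chain whose Lax matrix has norm at most $\|L\|$. Let $g(z)$ be the difference between the two flows at site $x_0$ and time $t\in[0,T]$.

On $\{\|L\|\le4\log N\}$ we have $|g|\le e^{-N^6}$ by Lemma \ref{lemm:LR}, and $|D^2g|\le e^{\cO(T\log^2N)}$ by Gronwall's lemma. Taylor's formula with step $e^{-N^6/2}$ gives $|Dg|\le1$ on $\{\|L\|\le\log N\}$. Hence $|D\Phi_t|\le N^{\cO(1)}$ on this invariant set. Negative times follow from the symmetry $p\mapsto-p$.

\emph{Step 3: noise and second derivatives.}
We treat the sign $+$, the other being identical. By Step 2, the propagator $D\Phi_{t-s}(\Phi_sz)$ of the linearized equation is bounded by some $U=N^{\cO(1)}$. Within distance $1$ of the orbit, the first two derivatives of the vector field $\cA$ are $\cO(\log^2N)$.

Subtract $\Phi_tz$ and the noise term from the perturbed solution, and call the result $\xi$. As long as $|\xi|\le\frac12$, it solves the linearized equation with a source of size at most $N|\xi|^2+N^4\sqrt\kappa$. If $K_0$ is large enough, Duhamel's formula and a continuity argument give $|\xi|\le2UTN^4\sqrt\kappa$.

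The linearizations along the two solutions then have coefficients that differ by $N^{\cO(1)}\sqrt\kappa$. For large $K_0$, Duhamel's formula shows that the perturbed propagator is at most $2U$. The second variation solves the same linear equation with a source quadratic in the first variation, so it is at most $NT(2U)^3$. The case $\kappa=0$ gives the second derivative of $\Phi_t$.
\end{proof}

\subsection{Solitons on an arbitrary background}
For $\lambda\in[v,3v]$ put
\[
\varphi_\lambda(s)=-\log(1-s/\lambda),\qquad Q_\lambda=S\,\Phi^{-2\varphi_\lambda}.
\]
Note that $|\varphi_\lambda|\le1/99$. A \emph{factorization} of a state $y=(r,p)$ is a pair of positive sequences $(u,w)$ on $\ZZ$ with
\begin{equation}\label{eq:fact}
p_x=\lambda-u_x-w_{x-1},\qquad a_x^2=u_xw_x .
\end{equation}
It is determined by $y$ and any one of the $u_x$. Its \emph{Darboux transform} is the state given by
\begin{equation}\label{eq:darb}
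\tilde p_x=\lambda-u_x-w_x,\qquad\tilde a_x^2=w_xu_{x+1}.
\end{equation}

\begin{lemm}\label{lemm:branches}
Let $y\in\cX$ satisfy $\|L(y)\|\le10R$. Then $y$ has two periodic factorizations $(u^+,w^+)$ and $(u^-,w^-)$, whose Darboux transforms are $\Phi^{\varphi_\lambda}y$ and $S\Phi^{-\varphi_\lambda}y$ respectively. They satisfy
\[
|u_x^+-\lambda|,\ |w_x^--\lambda|\le10R,\qquad u_x^-,\ w_x^+\le10^{-5}\lambda ,
\]
and their logarithms are tame functions of $y$.
\end{lemm}

\begin{proof}
Apply Lemma \ref{lemm:hier}(2) to $\varphi_\lambda$. We get $\lambda-L(y)=\lambda CC^T$ and $\lambda-L(\Phi^{\varphi_\lambda}y)=\lambda C^TC$. The lower triangular operator $C=(1-L/\lambda)(C^{-1})^T$ has only one subdiagonal. So
\[
u_x^+=\lambda C_{xx}^2,\qquad w_x^+=\lambda C_{x+1,x}^2
\]
is a factorization with the stated transform. The formula for $C_{xx}$ gives $|u_x^+-\lambda|\le\|L\|$ and the tameness of $\log u_x^+$. The claims about $w^+$ follow from $w_x^+=a_x^2/u_x^+$.

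Next let $(u',w')$ be this factorization for the state $\Phi^{-\varphi_\lambda}y$, so that its transform is $y$. Put $u_x^-=w_x'$ and $w_x^-=u_{x+1}'$. Comparing \eqref{eq:fact} with \eqref{eq:darb} shows that $(u^-,w^-)$ factorizes $y$ and has transform $S\Phi^{-\varphi_\lambda}y$.
\end{proof}

A soliton is an interface between these two factorizations.

\begin{lemm}[Passage of a soliton]\label{lemm:kink}
Let $z\in\cK_5$, $\lambda\in[v,3v]$ and $\theta\in[\frac14,\frac12]$. The state $y=\Phi^{-\varphi_\lambda}z$ has a factorization with $u_{-N}=\theta\lambda$. Its Darboux transform is the initial value of a solution $\tilde z(t)$ of \eqref{eq:Toda} on $\ZZ$. This solution satisfies $|\tilde p_x|,\tilde a_x\le2\lambda$ and
\[
|\tilde z(0)_\inn-z_\inn|\le e^{-N/2},\qquad|\tilde z(T)_\inn-(\Phi_TQ_\lambda z)_\inn|\le e^{-N/2}.
\]
For $|x|\le N^6$, the coordinates $\tilde z(0)_x$ are tame functions of $z$.
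\end{lemm}

\begin{proof}
Let $y(t)=\Phi_ty$. We use the standard compatibility of the Lax pair \cite[Chapter 12]{Tes00}. It says that every sequence solving $L\psi=\lambda\psi$ at time $0$ extends uniquely to a solution of $L\psi=\lambda\psi$, $\dot\psi=B\psi$ along $y(t)$.

If $\psi>0$, then $u_x=a_x\psi_{x+1}/\psi_x$ and $w_x=a_x\psi_x/\psi_{x+1}$ factorize $y(t)$. The equation $\dot\psi=B\psi$ becomes
\begin{equation}\label{eq:logpsi}
\partial_t\log\psi_x=\tfrac12(\lambda-p_x)-u_x .
\end{equation}
It follows that $\dot u_x=u_x(w_x-w_{x-1})$ and $\dot w_x=w_x(u_{x+1}-u_x)$. Differentiating \eqref{eq:darb} now shows that the Darboux transform solves \eqref{eq:Toda}.

Let $\psi^\pm(0)>0$ correspond to the two factorizations of $y$ in Lemma \ref{lemm:branches}. Under a shift by one period they are multiplied by a number larger than $1$ and a number smaller than $1$, respectively. By uniqueness this property persists in time. The space of solutions of $L\psi=\lambda\psi$ has dimension two, so $\psi^\pm(t)$ correspond to the two periodic factorizations of $y(t)$. They remain positive by continuity. Their Darboux transforms are $\Phi_tz$ and $\Phi_tQ_\lambda z$.

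Take $\psi=\psi^++\psi^-$ and put $\varrho_x=\psi_x^-/\psi_x^+$. Then
\begin{equation}\label{eq:ratio}
\frac{u_x}{u_x^+}=\frac{w_x^+}{w_x}=\frac{1+\varrho_{x+1}}{1+\varrho_x},\qquad
\frac{u_x}{u_x^-}=\frac{w_x^-}{w_x}=\frac{1+\varrho_{x+1}^{-1}}{1+\varrho_x^{-1}} .
\end{equation}
Moreover, by Lemma \ref{lemm:branches} and \eqref{eq:logpsi},
\begin{equation}\label{eq:rho}
\frac{\varrho_{x+1}}{\varrho_x}=\frac{u_x^-}{u_x^+}\in\Big[\frac{e^{-r_x}}{4\lambda^2},\frac1e\Big],\qquad
\partial_t\log\varrho_x=u_x^+-u_x^-\ge1 .
\end{equation}
The condition $u_{-N}(0)=\theta\lambda$ is met by normalizing $\psi^\pm$ so that
\[
\varrho_{-N}(0)=\frac{u_{-N}^+-\theta\lambda}{\theta\lambda-u_{-N}^-}\in[\tfrac12,4].
\]

By \eqref{eq:rho}, $\varrho_x(0)\le4e^{-N}$ for $x\ge0$. Since $y\in\cK_6$, we also have $\log\varrho_{N+2}(0)\ge-\cO(N^4)$. As $T=N^5$, this gives $\varrho_x(T)\ge e^N$ for $x\le N+2$. The two approximations now follow from \eqref{eq:ratio} and \eqref{eq:darb}.

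The bounds on $\tilde p$ and $\tilde a$ follow from $0<u_x,w_x<\lambda+5R$, which is a consequence of \eqref{eq:fact}. Finally, $\log\varrho_x(0)$ is tame for $|x|\le N^6+2$ by \eqref{eq:rho}, and $s\mapsto\log(1+e^s)$ has bounded derivatives. So \eqref{eq:ratio} gives the tameness.
\end{proof}

For $\xi\in[0,1]$ we define $Jz\in\cX$ as follows. Its coordinates at the sites $-N^6\le x<N^6$ are those of $\tilde z(0)$, except that the last bond is $r_{N^6-1}=\xi$. The map $J$ depends on $(\lambda,\theta,\xi)$, it is tame on $\cK_5$, and $\|L(Jz)\|\le6\lambda\le\log N$.

\begin{lemm}[Cost of a soliton]\label{lemm:cost}
Let $I\subset[v,3v]$ be an interval. Let $\lambda$, $\log\theta$ and $\xi$ be independent and uniformly distributed on $I$, $[-\log4,-\log2]$ and $[0,1]$. Then, for every measurable $g\ge0$,
\[
\EE\int_{\cK_5}g(Jz)\,d\mu(z)\le N^{\cO(1)}|I|^{-1}\int g\,d\mu .
\]
\end{lemm}

\begin{proof}
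Relabel the sites $-N^6,\dots,N^6-1$ as $0,\dots,n$, and let $k$ be the new label of $-N$. The numbers $\log u_x,\log w_x$ for $0\le x\le n$, together with $\lambda$, form $2n+3$ coordinates. Through \eqref{eq:fact} and \eqref{eq:darb} they determine
\begin{align*}
Y&=\big(p_1,\dots,p_n,\ r_0,\dots,r_n,\ \log u_k,\ \lambda\big),\\
Y'&=\big((\tilde p_x)_{0\le x\le n,\,x\ne k},\ \tilde r_0,\dots,\tilde r_{n-1},\ \log u_0,\ \log w_n,\ \lambda\big).
\end{align*}

From $Y$ one recovers the $u$'s and $w$'s one at a time, moving outwards from $u_k$. From $Y'$ one recovers them moving inwards from $u_0$ and $w_n$. Both changes of variables are thus injective and triangular. In both, each bond contributes a factor $1$ to the absolute value of the Jacobian, and the momenta contribute
\[
\prod_{x<k}w_x\prod_{x>k}u_x .
\]
So $Y\mapsto Y'$ preserves volume.

Let $\tilde Y$ be obtained from $Y'$ by replacing $\lambda$ with $\tilde p_k=\lambda-u_k-w_k$. Fix the other entries of $Y'$, and consider the recursions
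\[
u_{x+1}=\frac{\tilde a_x^2}{\lambda-\tilde p_x-u_x}\quad(x<k),\qquad
w_{x-1}=\frac{\tilde a_{x-1}^2}{\lambda-\tilde p_x-w_x}\quad(x>k).
\]
By induction, the values of $\lambda$ for which all terms are positive form a half-line, and $u_k$ and $w_k$ decrease on it. Hence $\partial\tilde p_k/\partial\lambda\ge1$. The map $Y\mapsto\tilde Y$ is therefore injective, with Jacobian at least $1$ in absolute value.

Let $\mathcal H$ and $\tilde{\mathcal H}$ be the energies of the momenta and bonds listed in $Y$ and $\tilde Y$. Expanding the squares in \eqref{eq:fact} and \eqref{eq:darb}, all bulk terms cancel and we find
\[
\tilde{\mathcal H}-\mathcal H=\frac{\lambda^2}2+\sum_{s\in(u_0,\,w_n)}\Big(\frac{s^2}2-\lambda s+P\log s\Big),
\]
where the sum has the two terms $s=u_0$ and $s=w_n$. Since $u_0,w_n\le2\lambda$,
\[
e^{-\beta\mathcal H}\le e^{\beta\lambda^2/2}(u_0w_n)^{\beta P}e^{-\beta\tilde{\mathcal H}} .
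\]

For each $\lambda$, the map $z\mapsto y$ preserves $\mu$. So the density of $Y$ is $\lesssim|I|^{-1}$ times the Gibbs density of its momenta and bonds. The Gibbs normalizations for $Y$ and for $\tilde Y$ differ by a constant factor, because one bond is traded for one momentum.

We pass to $\tilde Y$ and integrate over $\log u_0,\log w_n\le\log(6v)$. This gives a factor $\lesssim v^{2\beta P}\le N$. The law of $\xi$ has bounded density with respect to the Gibbs law of a bond. Finally, $e^{\beta\lambda^2/2}\le e^{9\beta v^2/2}=N^{\cO(1)}$, by the choice of $v$.
\end{proof}

\subsection{Quasimodes are almost invariant under Darboux transformations}

\begin{prop}\label{prop:passage}
For every $K\ge8$ there is $K'$, depending only on $K$, such that the following holds if $\varepsilon\le N^{-K'}$. Every interval $I\subset[v,3v]$ of length $N^{-K}$ contains a point $\lambda$ for which there are $N^{-K}$-small maps $E,E'$ with
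\[
\|f-f\circ Q_\lambda\circ E\|_{L^2(\cK_3,\mu)}\le N^{-K},\qquad
\|f\circ Q_\lambda-f\circ E'\|_{L^2(\cK_3,\mu)}\le N^{-K}.
\]
\end{prop}

\begin{proof}
Let $(\lambda,\theta,\xi)$ be as in Lemma \ref{lemm:cost}. Independently, let $b$ and $b'$ be independent planar Brownian paths on $[0,T]$, each conditioned to stay bounded by $N^3$. The conditioning event has probability at least $\frac12$. For $z\in\cK_5$ define
\begin{align*}
z^1&=Jz&&\text{(insert the soliton)},\\
z^2&=\Psi_T^b\,z^1&&\text{(let it pass)},\\
z^3&=\big(z^2_\inn,(\Phi_TQ_\lambda z)_\out\big)&&\text{(remove it)},\\
z^4&=\Psi_{-T}^{b'}\,z^3&&\text{(go back in time)}.
\end{align*}
Put
\[
E_1z=(z^1_\inn,z_\out),\qquad E_3z=Q_\lambda^{-1}\Phi_{-T}z^3,\qquad E_4z=Q_\lambda^{-1}z^4 .
\]

Let $\kappa$ be a large negative power of $N$. By Lemma \ref{lemm:LR}, $(\Phi_Tz^1)_\inn$ is within $e^{-N^6}$ of $\tilde z(T)_\inn$. Lemma \ref{lemm:kink} and Proposition \ref{prop:stable} then give
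\[
|z^3-\Phi_TQ_\lambda z|+|z^4-Q_\lambda z|\le N^{\cO(1)}\sqrt\kappa .
\]
In particular, the Lax operators of $z^3$ and $z^4$ have norm at most $6R$. So $E_1,E_3,E_4$ are compositions of boundedly many tame maps on $\cK_5$, and they move points by at most $N^{\cO(1)}\sqrt\kappa$.

We now fix the exponent of $\kappa$, depending only on $K$, so that by Lemma \ref{lemm:small}(3) these three maps agree on $\cK_4$ with $N^{-K-1}$-small maps. We use the same letters for the small maps.

Let $\eta=\varepsilon^2(T^2+T/\kappa)$. By Lemma \ref{lemm:cost} and \eqref{eq:inv},
\[
\EE\int_{\cK_4}|f(z^2)-e^{i\omega T}f(z^1)|^2\,d\mu(z)\le N^{K+\cO(1)}\eta .
\]
The map $z\mapsto z^3=\Phi_TQ_\lambda E_3z$ does not depend on $b'$. For all values of the other parameters, it sends $1_{\cK_4}\mu$ to a measure bounded by $2\mu$. So \eqref{eq:inv}, read for the time-reversed process, gives
\[
\EE\int_{\cK_4}|f(z^4)-e^{-i\omega T}f(z^3)|^2\,d\mu(z)\lesssim\eta .
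\]

Since $f$ depends only on the inner variables, $f(z^2)=f(z^3)$ and $f(z^1)=f(E_1z)$. The two phases cancel. Thus, for some value of $(\lambda,\theta,\xi,b,b')$,
\[
\|f\circ E_1-f\circ Q_\lambda\circ E_4\|^2_{L^2(\cK_4,\mu)}\le N^{K+\cO(1)}\eta .
\]
The right side is at most $N^{-2K-2}$ if $K'$ is large. We compose with $E_1^{-1}$ and with $E_4^{-1}$, and use Lemma \ref{lemm:small}(1). This gives the claim, with $E=E_4E_1^{-1}$ and $E'=E_1E_4^{-1}$.
\end{proof}

\subsection{From Darboux transformations to the lattice shift}
As $\lambda\to\infty$, the map $Q_\lambda$ tends to $S$. Very fast solitons are too improbable to be used, so we reach $\lambda=\infty$ by extrapolation. The coefficients have to be integers, because they will count soliton passages.

\begin{lemm}\label{lemm:extra}
Let $m=\lceil10\log N\rceil$, and let $\lambda_i^0=2mv/(m+i)\in[v,2v]$ for $0\le i\le m$. There are integers $n_i$ with $\sum_in_i=1$ and $\sum_i|n_i|\le16^m\le N^{29}$ such that, whenever $0\le\lambda_i-\lambda_i^0\le N^{-40}$,
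\[
\Big|\sum_in_i\varphi_{\lambda_i}\Big|\le2N^{-10}.
\]
\end{lemm}

\begin{proof}
Take the Lagrange coefficients that evaluate a polynomial at $0$ from its values at $m,\dots,2m$:
\[
n_i=\prod_{j\ne i}\frac{m+j}{j-i}=(-1)^i\binom{m+i-1}{i}\binom{2m}{m-i}.
\]
They are integers, and $\sum_i|n_i|\le4^m\cdot4^m$. They satisfy $\sum_in_i=1$ and $\sum_in_i(\lambda_i^0)^{-k}=0$ for $1\le k\le m$.

We have $\varphi_\lambda(s)=\sum_{k\ge1}(s/\lambda)^k/k$, and $|s/\lambda|\le1/100$ on the disc $|s|<100R$. Also $|\varphi_\lambda-\varphi_{\lambda'}|\le|\lambda-\lambda'|$. So the quantity in question is at most $16^m(100^{-m}+N^{-40})\le2N^{-10}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:none}]
Let $K\ge40$ be an absolute constant, to be chosen below. Let $K_*=\max(K',20)$, with $K'$ from Proposition \ref{prop:passage}, and suppose that $f$ is an $N^{-K_*}$-quasimode. For each $i$, choose $\lambda_i\in[\lambda_i^0,\lambda_i^0+N^{-K}]$ as in that proposition. Put $\chi=\sum_in_i\varphi_{\lambda_i}$. By Lemma \ref{lemm:hier},
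\begin{equation}\label{eq:word}
\prod_iQ_{\lambda_i}^{Nn_i}=S^N\,\Phi^{-2N\chi},\qquad|2N\chi|\le4N^{-9}.
\end{equation}

\emph{Step 1: ordering the factors.}
The product has $n=N\sum_i|n_i|\le N^{30}$ factors $Q_{\lambda_i}^{\pm1}$. We order them by following the exponents $\lfloor sn_i\rfloor$ as $s$ increases from $0$ to $N$, making simultaneous jumps one at a time. Let $G_0=\id,G_1,\dots,G_n$ be the partial products.

The exponents $k_i$ of any partial product satisfy $|k_i-sn_i|\le1$ for some $s\in[0,N]$. So each $G_k$ is a power of $S$ composed with some $\Phi^\varphi$, where
\[
|\varphi|\le2N|\chi|+2(m+1)/99\le\log N .
\]
By Lemma \ref{lemm:hier}, $G_k$ preserves $\mu$ and maps $\cK_2$ into $\cK_3$. Moreover $G_k$ and $G_k^{-1}$ are tame, with exponents that do not depend on $K$.

\emph{Step 2: telescoping.}
At each step, either $G_k=Q_{\lambda_i}G_{k-1}$ or $G_{k-1}=Q_{\lambda_i}G_k$ for some $i$. Let $E,E'$ be the small maps that belong to $\lambda_i$. In the first case consider $G_{k-1}^{-1}EG_{k-1}$, and in the second $G_k^{-1}E'G_k$. By Lemma \ref{lemm:small}(4), this map agrees on $\cK_2$ with an $N^{\cO(1)-K}$-small map $F_k$. In both cases, Proposition \ref{prop:passage} gives
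\begin{equation}\label{eq:step}
\|f\circ G_{k-1}-f\circ G_k\circ F_k\|_{L^2(\cK_2,\mu)}\le N^{-K}.
\end{equation}

We fix $K$ so large that all the maps $\Theta_k=F_k\circ\dots\circ F_1$ are $N^{-8}$-small. They send $\cK_1$ into $\cK_2$, and they send $\mu$ to a measure bounded by $2\mu$. Composing \eqref{eq:step} with $\Theta_{k-1}$ and summing over $k$, we obtain
\[
\|f-f\circ G_n\circ\Theta_n\|_{L^2(\cK_1,\mu)}\le2N^{30-K}=o(1).
\]
By Lemma \ref{lemm:hier}(4) and Lemma \ref{lemm:small}(2), the map $\Phi^{-2N\chi}$ in \eqref{eq:word} agrees on $\cK_2$ with an $N^{-8}$-small map. Hence there is an $N^{-7}$-small map $\Theta$ such that
\[
\|f-f\circ S^N\circ\Theta\|_{L^2(\cK_1,\mu)}=o(1).
\]
Together with Proposition \ref{prop:tight}, this gives
\begin{equation}\label{eq:one}
\int_{\cK_1}\bar f\cdot(f\circ S^N\circ\Theta)\,d\mu=1+o(1).
\end{equation}

\emph{Step 3: independence.}
The function $f\circ S^N$ depends only on $z_\out$, so it is independent of $f$ under $\mu$. Therefore $g=\bar f\cdot(f\circ S^N)$ satisfies $\mu(g)=0$ and $\|g\|=1$.

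The map $\Theta'z=(z_\inn,(\Theta z)_\out)$ is again $N^{-7}$-small, and the integrand in \eqref{eq:one} equals $g\circ\Theta'$. Let $\rho$ be the density, with respect to $\mu$, of the image of $1_{\cK_1}\mu$ under $\Theta'$. Then $0\le\rho\le1+o(1)$ and $\mu(\rho)=\mu(\cK_1)=1-o(1)$, so $\|\rho-1\|=o(1)$. The left side of \eqref{eq:one} is thus
\[
\int g\rho\,d\mu=\int g\,(\rho-1)\,d\mu=o(1).
\]
All the $o(1)$ terms are uniform in $f$ and $\omega$, so this contradicts \eqref{eq:one} for large $N$.
\end{proof}

\appendix
\section{Maps close to the identity}

\begin{lemm}\label{lemm:small}
Let $\delta\le N^{-7}$ and $1\le j\le8$.
\begin{enumerate}
\item A $\delta$-small map $E$ is a bijection with $2\delta$-small inverse, and $E(\cK_j)\subset\cK_{j+1}$. The density of $E_*\mu$ with respect to $\mu$ is $1+o(1)$, uniformly. A composition of $k\le1/\delta$ such maps is $2k\delta$-small.
\item Suppose that $F-\id$ is bounded by $\delta$ and locally $\delta$-Lipschitz on the $\frac1{20}$-neighbourhood of $\cK_j$. Then $F$ agrees on $\cK_j$ with a $21\delta$-small map. This part holds for every $\delta>0$.
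\item Suppose that $F$ is tame on $\cK_{j+1}$ and that $|F-\id|\le\delta$ there. Then $F$ agrees on $\cK_j$ with an $N^{\cO(1)}\sqrt\delta$-small map.
\item Let $G$ be a bijection of $\{\|L\|\le10R\}$ that preserves $\|L\|$, with $G$ and $G^{-1}$ tame. If $E$ is $\delta$-small, then $G^{-1}EG$ agrees on $\cK_2$ with an $N^{\cO(1)}\delta$-small map.
\end{enumerate}
\end{lemm}

\begin{proof}
(1): The inverse is obtained from the contraction principle. Almost everywhere, the eigenvalues of $DE$ lie within $\delta$ of $1$, so the Jacobian is $1+\cO(M\delta)$. Also $|H\circ E-H|\lesssim MR^2\delta$, because $E$ is the identity outside $\cK_9$. Both errors are $o(1)$, and the change of variables formula for bi-Lipschitz maps gives the claim on the density. The last assertion follows from $(1+\delta)^k-1\le2k\delta$.

(2): Multiply $F-\id$ by the cutoff $\max\big(1-20\operatorname{dist}(\cdot,\cK_j),0\big)$.

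(3): Taylor's formula with step $\sqrt\delta$ gives $|DF-1|\le N^{\cO(1)}\sqrt\delta$ on the $\frac1{20}$-neighbourhood of $\cK_j$. Now apply (2).

(4): Put $d=(E-\id)\circ G$. On $\cK_3$ we have
\[
G^{-1}EGz-z=\int_0^1DG^{-1}\big(Gz+s\,d(z)\big)\,d(z)\,ds .
\]
Both the size and the local Lipschitz constant of the right side are at most $N^{\cO(1)}\delta$. Now apply (2).
\end{proof}

\end{document}
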